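\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
\newcommand{\cV}{\mathcal V}
\newcommand{\cO}{\mathcal O}
\newcommand{\MNA}{\mathrm M^{\mathrm{NA}}}
\newcommand{\JNA}{\mathrm J^{\mathrm{NA}}}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\DF}{DF}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}

\title[K-stable surfaces without cscK metrics]{K-stable surfaces without constant scalar curvature K\"ahler metrics}
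\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Yau--Tian--Donaldson conjecture is false in complex dimension two. First we write the non-Archimedean K-energy of a test configuration of a surface as an integral along a convex path of divisors. Then we find a configuration of twelve curves for which this integral is positive on every nonzero rational path, but vanishes on a path defined over $\Q(\sqrt[3]{2})$. Finally we place this configuration in projective surfaces. Every smooth projective surface, in particular $\PP^2$, has a blow-up at finitely many points which has no holomorphic vector fields and carries a K-stable polarization without a cscK metric. There is also a simply connected example with ample canonical bundle.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The central existence problem of K\"ahler geometry is to decide which K\"ahler classes contain a metric of constant scalar curvature (cscK). For the class of an ample line bundle, the following answer was proposed by Yau, Tian and Donaldson; see \cite{Do02} and the survey \cite{Sz}.

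\begin{conj}\label{ytd}
Let $X$ be a projective manifold without nonzero holomorphic vector fields, and let $L$ be an ample line bundle on $X$. Then $c_1(L)$ contains a cscK metric if and only if $(X,L)$ is K-stable.
\end{conj}

Stability is necessary \cite{St}. In the form which allows automorphisms, it is sufficient for anticanonically polarized Fano manifolds \cite{CDS,Ti} and, by a theorem of Donaldson \cite{Do09}, for all polarized toric surfaces. Chen and Zheng \cite{CZ} introduced the pseudo-Calabi flow as a second order parabolic approach to cscK metrics. Their paper ends by asking whether K-stability of a toric surface makes this flow converge. Behind that question lies a more basic one: is K-stability the right condition on a general surface?

We prove that it is not, in any birational class.

\begin{thm}\label{main1}
Let $Z$ be any smooth complex projective surface. There are a blow-up $X$ of $Z$ at finitely many distinct points and an ample line bundle $L$ on $X$ such that
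\begin{enumerate}
\item $X$ has no nonzero holomorphic vector field;
\item $(X,L)$ is K-stable;
\item $(X,L)$ is not uniformly K-stable, and $c_1(L)$ contains no cscK metric and no extremal metric.
\end{enumerate}
\end{thm}

Conjecture \ref{ytd} holds for curves, so two is the lowest dimension in which it can fail. Taking $Z=\PP^2$ shows that Donaldson's theorem does not extend from toric surfaces to rational surfaces. The failure also occurs on minimal surfaces which are K\"ahler--Einstein in another class.

\begin{thm}\label{main2}
There are a simply connected smooth projective surface $X$ with ample canonical bundle and an ample line bundle $L$ on $X$ for which \textup{(1), (2)} and \textup{(3)} hold.
\end{thm}

In particular, the non-toric form of the question of Chen and Zheng has a negative answer.

\begin{cor}\label{flow}
On the K-stable surfaces of Theorems \ref{main1} and \ref{main2}, no solution of the pseudo-Calabi flow or of the Calabi flow in $c_1(L)$ converges to a cscK metric on $X$. This remains so if one passes to a sequence of times and applies automorphisms of $X$.
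\end{cor}

\noindent{\bf Remark.}
The idea that K-stability may overlook an obstruction located at an irrational parameter is due to Apostolov, Calderbank, Gauduchon and T\o nnesen-Friedman \cite{ACGT}. Liu \cite{Liu} recently used it to disprove the polystable form of the conjecture. His example is a fivefold with a $\C^*$-action, given by the Calabi ansatz; see also \cite{TZ}. Earlier, Hattori \cite{Ha} found surfaces which are J-stable but not uniformly so, together with singular examples of the same kind for K-stability. To our knowledge, Conjecture \ref{ytd} was open for smooth surfaces.

On the positive side, building on the estimates of Chen and Cheng \cite{CC}, Boucksom and Jonsson \cite{BJ} and Darvas and Zhang \cite{DZ} characterized the existence of cscK metrics by strengthened forms of K-stability. Trusiani \cite{Tr} then proved that uniform K-stability suffices. Our theorems show that uniformity cannot be dropped from his result, even for blow-ups of the plane.

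\medskip

Ross and Thomas \cite{RT} and Panov and Ross \cite{PR} showed that negative curves of high genus can destabilize a surface. However, the slope condition for a curve on a surface is a quadratic inequality with rational coefficients, and a double root of such a quadratic is rational. So this obstruction cannot hide at an irrational parameter. We use instead twelve curves which meet one another and enter the degeneration at different times. The ratios of their rates at the minimum of the K-energy are irrational, although all intersection numbers are rational. The proof has three steps.
\begin{itemize}
\item In Section \ref{energy} we bound the K-energy of an arbitrary test configuration from below by an integral along a convex path of divisors. No symmetry is assumed.
\item In Section \ref{model} we study this integral for paths supported on the twelve curves. An identity in $\Q(\sqrt[3]2)$ and a pointwise inequality determine its sign and its zeros.
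\item In Sections \ref{ambient}--\ref{cover} we construct surfaces on which no other curve can lower the integral.
\end{itemize}

\section{Notations and setup}

We work over $\C$. Let $X$ be a smooth projective surface, $L$ an ample $\Q$-line bundle and $V=L^2$. All the properties in Theorem \ref{main1} are unchanged when $L$ is multiplied by a positive rational number. We call $(X,L)$ \emph{normalized} if
\[
K_X\cdot L=L^2 .
\]
The average scalar curvature $\underline S=-2K_X\cdot L/V$ is then $-2$. We write $x_+=\max(x,0)$.

For test configurations we follow \cite{BHJ1}. A semiample test configuration can be pulled back to one, $(\cX,\cL)$, whose total space is smooth and dominates $X\times\C$. Let $(\bar\cX,\bar\cL)$ be its compactification over $\PP^1$ and let $\rho:\bar\cX\to X$ be the projection. Write
\[
\cX_0=\sum_E b_EE,\qquad \bar\cL=\rho^*L+\sum_E\gamma_Eb_EE\qquad(\gamma_E\in\Q).
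\]
Each component gives a valuation $\nu_E=b_E^{-1}\ord_E|_{\C(X)}$. It is trivial for the strict transform $E_0$ of $X\times\{0\}$. For the other components it is a positive rational multiple of the order of vanishing along a prime divisor over $X$. Let $A_X$ denote the log discrepancy, with $A_X(\nu_{E_0})=0$. The relative log canonical class is
\[
\cK=\rho^*K_X+\sum_EA_X(\nu_E)\,b_EE .
\]
The non-Archimedean K-energy and J-functional are
\begin{equation}\label{defM}
\MNA=\frac1V\,\cK\cdot\bar\cL^2+\frac{\underline S}{3V}\,\bar\cL^3,\qquad
\JNA=\gamma_{E_0}-\frac1{3V}\,\bar\cL^3 .
\end{equation}

The pair $(X,L)$ is \emph{K-stable} if the Donaldson--Futaki invariant $\DF$ is positive on every nontrivial normal ample test configuration. It is \emph{uniformly K-stable} if $\MNA\ge\delta\JNA$ on all semiample test configurations, for some $\delta>0$.

\begin{thm}[Boucksom--Hisamoto--Jonsson \cite{BHJ1}]\label{bhj}
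The functionals $\MNA$ and $\JNA$ are unchanged by pull-back and by adding a multiple of $\cX_0$ to $\cL$. On a normal ample test configuration, $\DF\ge\MNA$ and $\JNA\ge0$, and $\JNA=0$ only for the trivial one. If $\MNA<0$ for some semiample test configuration, then $\DF<0$ for some normal ample one.
\end{thm}

\begin{thm}[Berman--Darvas--Lu \cite{BDL}, Boucksom--Hisamoto--Jonsson \cite{BHJ2}]\label{bdl}
If $X$ has no nonzero holomorphic vector field and $c_1(L)$ contains a cscK metric, then $(X,L)$ is uniformly K-stable.
\end{thm}

\begin{thm}[Reider \cite{Re}]\label{reider}
Let $H$ be a line bundle on a smooth projective surface $S$, with $H^2\ge10$ and degree at least $3$ on every curve. Then $K_S+H$ is very ample.
\end{thm}

We also use standard facts on volumes \cite{La,BFJ}. A big $\R$-divisor $\Delta$ on a smooth surface has a Zariski decomposition. Its positive part $\Delta^+$ is the largest nef divisor which is $\le\Delta$. It is rational if $\Delta$ is, it has degree zero on each component of $\Delta-\Delta^+$, and $\vol(\Delta)=(\Delta^+)^2$. In any dimension $n$, the volume is locally Lipschitz on the N\'eron--Severi space and of class $C^1$ on the big cone. Its derivative in a direction $\xi$ is $n\Delta^{n-1}\cdot\xi$ if $\Delta$ is nef and big, and $2\Delta^+\cdot\xi$ if $n=2$.

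\begin{defn}
A function on an interval $[0,T)$ is \emph{admissible} if it is bounded, convex and nondecreasing, vanishes at $0$, and takes rational values at rational points. A path of vectors, or of divisors supported on finitely many curves, is admissible if all its coefficients are.
\end{defn}

\section{Energy functionals}\label{energy}

In this section $(X,L)$ is normalized and $D$ is a reduced divisor on $X$ with simple normal crossings. For an effective $\R$-divisor $N$, let $\langle N\rangle$ be the sum of those components of $D$ which occur in $N$. Put
\begin{equation}\label{defG}
G(N)=(K_X+\langle N\rangle)\cdot(L-N)-(L-N)^2 .
\end{equation}
Note that $G(0)=0$.

\begin{thm}\label{paths}
\textup{(a)} For every nontrivial normal ample test configuration there is an admissible path $(N_\lambda)_{0\le\lambda<T}$ of effective divisors on $X$, with $L-N_\lambda$ nef, such that
\[
\frac V2\,\MNA\ \ge\ \int_0^TG(N_\lambda)\,d\lambda .
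\]
The inequality is strict if $N_\lambda\equiv0$.

\textup{(b)} Let $D_v$ be distinct components of $D$, let $c>0$ and $t_v\in(0,1]$ be rational, and put
\[
N_\lambda=\sum_v\frac c{t_v}(\lambda-1+t_v)_+\,D_v .
\]
If $L-N_\lambda$ is ample for $0\le\lambda\le1$, then there is a semiample test configuration with
\[
\frac V2\,\MNA=\int_0^1G(N_\lambda)\,d\lambda,\qquad
V\JNA=\int_0^1\big(V-(L-N_\lambda)^2\big)\,d\lambda .
\]
\end{thm}

The proof rests on an exact formula. Describing a test configuration by a concave family of linear systems goes back to \cite{RT,RWN}, and reading the K-energy as a derivative of the volume is taken from Li \cite{Li}. Related formulas appear in \cite{Ha,Xi}. We give a complete derivation.

Let $(\cX,\cL)$ be smooth, dominating and semiample, with all $\gamma_E\ge0$, and put $T=\gamma_{E_0}$. Choose a birational morphism $\pi:Y\to X$ from a smooth surface such that $\nu_E=s_E\ord_{F_E}$ for every $E\ne E_0$, where $F_E\subset Y$ is a curve and $s_E\in\Q_{>0}$. For a curve $F\subset Y$ put
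\[
\beta_F(\lambda)=\max_{E:\,F_E=F}\frac{\lambda-\gamma_E}{s_E},\qquad
\Delta_\lambda=\sum_F\beta_F(\lambda)_+\,F,
\]
where $\max\emptyset=-\infty$. The coefficients of $\Delta_\lambda$ are convex and nondecreasing in $\lambda$, and $\Delta_0=0$.

\begin{lem}\label{formula}
The divisor $\pi^*L-\Delta_\lambda$ is big for $0\le\lambda<T$. If $L_\lambda$ is its positive part, then
\begin{align*}
\frac V2\,\MNA&=\int_0^T\Big[L_\lambda\cdot\Big(\pi^*K_X+\sum_{\beta_F(\lambda)>0}A_X(F)F\Big)-L_\lambda^2\Big]d\lambda,\\
V\JNA&=\int_0^T(V-L_\lambda^2)\,d\lambda .
\end{align*}
\end{lem}

\begin{proof}
Adding a positive multiple of $\cX_0$ to $\cL$ translates $\lambda$ and adds an initial interval on which both integrands vanish. So we may assume that all $\gamma_E$ are positive and that $\bar\cL$ is semiample and big.

Let $s$ be a small rational number and $m$ a sufficiently divisible integer. The sections of $m(\bar\cL+s\cK)$ are spanned by $\C^*$-eigenvectors $\sigma t^{-j}$, where $\sigma\in H^0(X,m(L+sK_X))$ and $t$ is the coordinate on $\C$. Such a vector is regular at $t=\infty$ if and only if $j\ge0$. It is regular along $E$ if and only if
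\[
\nu_E(\sigma)\ge j-m\big(\gamma_E+sA_X(\nu_E)\big).
\]
For $E=E_0$ this says $j\le mT$. Since $A_X(\nu_E)=s_EA_X(F_E)$, the remaining conditions say that $\pi^*\sigma$ vanishes along $m\Delta_{j/m,s}$, where
\[
\Delta_{\lambda,s}=\sum_F\big(\beta_F(\lambda)-sA_X(F)\big)_+F .
\]

Take $s=0$. Some eigenvector does not vanish identically on $E_0$, and it has $j=mT$. Hence $\pi^*L-\Delta_T$ is $\Q$-effective. As $\Delta_\lambda\le(\lambda/T)\Delta_T$ and $\pi^*L$ is big, $\pi^*L-\Delta_\lambda$ is big for $\lambda<T$.

Now sum over $j$ and let $m\to\infty$. The dimensions are monotone in $j$, so the Riemann sums converge and give
\begin{equation}\label{volume}
\vol(\bar\cL+s\cK)=3\int_0^T\vol\big(\pi^*(L+sK_X)-\Delta_{\lambda,s}\big)\,d\lambda .
\end{equation}
At $s=0$ this reads $\bar\cL^3=3\int_0^TL_\lambda^2\,d\lambda$. The integrand in \eqref{volume} is Lipschitz in $s$, uniformly in $\lambda$. It is differentiable at $s=0$ except for the finitely many $\lambda$ at which some $\beta_F$ vanishes. Differentiating, we obtain
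\[
3\,\cK\cdot\bar\cL^2=6\int_0^TL_\lambda\cdot\Big(\pi^*K_X+\sum_{\beta_F(\lambda)>0}A_X(F)F\Big)d\lambda .
\]
Substituting both identities and $\underline S=-2$ in \eqref{defM} proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{paths}]
(a) Pull back the test configuration and arrange that $\gamma_E\ge0$. Let $\hat N_\lambda=\pi^*L-L_\lambda$. This is the smallest divisor $\hat N\ge\Delta_\lambda$ for which $\pi^*L-\hat N$ is nef. By this minimality, its coefficients are convex and nondecreasing in $\lambda$, and $\hat N_0=0$. They are rational when $\lambda$ is. They are bounded because $L_\lambda$ is nef. The supports increase and have a bounded number of components. Hence $N_\lambda=\pi_*\hat N_\lambda$ is an admissible path, and $L-N_\lambda=\pi_*L_\lambda$ is nef.

Since $L_\lambda$ is nef, the negativity lemma gives
\begin{equation}\label{negativity}
\hat N_\lambda\ge\pi^*N_\lambda,\qquad L_\lambda^2\le(L-N_\lambda)^2 .
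\end{equation}
Let $F$ be a component of $\pi^*\langle N_\lambda\rangle$. By \eqref{negativity}, $F$ occurs in $\hat N_\lambda$. So either $\beta_F(\lambda)>0$, or $F$ lies in the negative part of $\pi^*L-\Delta_\lambda$ and $L_\lambda\cdot F=0$. Also $A_X(F)\ge\ord_F\langle N_\lambda\rangle$, because $D$ has simple normal crossings. Therefore
\[
\sum_{\beta_F(\lambda)>0}A_X(F)\,L_\lambda\cdot F\ \ge\ L_\lambda\cdot\pi^*\langle N_\lambda\rangle=(L-N_\lambda)\cdot\langle N_\lambda\rangle .
\]
Lemma \ref{formula} now yields
\[
\frac V2\,\MNA\ge\int_0^TG(N_\lambda)\,d\lambda+\int_0^T\big((L-N_\lambda)^2-L_\lambda^2\big)\,d\lambda .
\]
The last integral is nonnegative. If $N_\lambda\equiv0$, it equals $V\JNA>0$.

(b) Let $\lambda_j$ run through $0$, $1$ and the numbers $1-t_v$. For sufficiently divisible $m$, consider the ideal
\[
\mathfrak a=\sum_j\cO_X(-mN_{\lambda_j})\,t^{m(1-\lambda_j)}
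\]
on $X\times\C$. It contains $t^m$, and $\mathfrak a\otimes L^m$ is globally generated. Let $\cX$ be an equivariant log resolution, with $\mathfrak a\cO_\cX=\cO(-\Sigma)$. Then $\cL=\rho^*L+\cX_0-\Sigma/m$ is semiample, and
\[
\gamma_E=\max_{0\le\lambda\le1}\big(\lambda-\nu_E(N_\lambda)\big).
\]
In particular $\gamma_E\ge0$, $T=1$ and $\Delta_\lambda\le\pi^*N_\lambda$. By minimality, $\hat N_\lambda\le\pi^*N_\lambda$.

At the generic point of $D_v\times\{0\}$ the ideal $\mathfrak a$ is monomial. Its Newton polygon has a single compact edge, from $(0,mt_v)$ to $(mc,0)$. So some component $E$ has $\nu_E=(t_v/c)\ord_{D_v}$, and then $\gamma_E=1-t_v$. Hence $\pi_*\Delta_\lambda=N_\lambda$. The negativity lemma now gives $\hat N_\lambda\ge\pi^*N_\lambda$, so $L_\lambda=\pi^*(L-N_\lambda)$.

In Lemma \ref{formula} the $\pi$-exceptional curves then contribute nothing. The other curves with $\beta_F(\lambda)>0$ are the strict transforms of the components of $\langle N_\lambda\rangle$, and they have $A_X(F)=1$. This gives both formulas.
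\end{proof}

\section{A functional with an irrational zero}\label{model}

\subsection{A weighted graph}
The following lemma is the arithmetic input of the paper.

\begin{lem}\label{graph}
There is a bipartite graph with three upper and nine lower vertices, none isolated, with positive integer weights $m_{vw}$ on its edges and numbers $t_v\in(0,1]\cap\Q(\sqrt[3]2)$ on its vertices, which has the following properties.
\begin{enumerate}
\item For each edge from an upper vertex $v$ to a lower vertex $w$, the ratio $\theta_{vw}=t_w/t_v$ is irrational and less than $1$.
\item For each lower vertex $w$, the sum $\sum_vm_{vw}\theta_{vw}$ is rational.
\item For each upper vertex $v$, the sums $\sum_wm_{vw}\theta_{vw}$ and $\sum_wm_{vw}\theta_{vw}^2$ are rational.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\alpha=\sqrt[3]2$. The upper vertices are $0,1,2$, read modulo $3$, with $t_0=1$, $t_1=\alpha^{-1}$ and $t_2=\alpha^{-2}$. Thus $t_i/t_{i+1}=\epsilon_i\alpha$, where $\epsilon_0=\epsilon_1=1$ and $\epsilon_2=\frac12$. The lower vertices are the pairs $w=(i,u)$ with $u\in\{\frac14,1,4\}$, and $(i,u)$ is joined to $i$ and $i+1$. For rational numbers $0<r_{i,u}<\frac12$, to be chosen below, put
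\[
t_w=\frac{r_{i,u}\,t_i}{1+u\alpha},\qquad m_{iw}=\frac{m}{r_{i,u}},\qquad m_{i+1,w}=\frac{mu}{\epsilon_i\,r_{i,u}},
\]
where $m$ is a positive integer which clears the denominators. Then
\[
\theta_{iw}=\frac{r_{i,u}}{1+u\alpha},\qquad \theta_{i+1,w}=\frac{\epsilon_i\,r_{i,u}\,\alpha}{1+u\alpha},
\]
so (1) holds. Moreover
\[
m_{iw}\theta_{iw}=\frac m{1+u\alpha},\qquad m_{i+1,w}\theta_{i+1,w}=\frac{mu\alpha}{1+u\alpha}.
\]
Hence the sum in (2) is $m$, and the first sum in (3) is $3m$. The second sum in (3), at the vertex $i$, is
\begin{equation}\label{second}
m\sum_u\Big(r_{i,u}\,\frac1{(1+u\alpha)^2}+\epsilon_{i-1}\,r_{i-1,u}\,\frac{u\alpha^2}{(1+u\alpha)^2}\Big).
\end{equation}

From $(1+u\alpha)(1-u\alpha+u^2\alpha^2)=1+2u^3$ we get, modulo $\Q$,
\begin{align*}
\frac1{(1+u\alpha)^2}&\equiv\frac{u}{(1+2u^3)^2}\big[(2u^3-2)\,\alpha+3u\,\alpha^2\big],\\
\frac{u\alpha^2}{(1+u\alpha)^2}&\equiv\frac{u}{(1+2u^3)^2}\big[6u^2\,\alpha+(1-4u^3)\,\alpha^2\big].
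\end{align*}
In the basis $(\alpha,\alpha^2)$ these two classes are $\kappa_uU_u$ and $\kappa_uU'_u$, with $\kappa_u$, $U_u$ and $U'_u$ as in the table below. The table also defines integers $y_{i,u}$.
\[
\begin{array}{c|c|c|c|ccc}
u&\kappa_u&U_u&U'_u&y_{0,u}&y_{1,u}&y_{2,u}\\ \hline
1/4&8/363&(-21,8)&(4,10)&184&238&306\\
1&1/3&(0,1)&(2,-1)&140&155&30\\
4&4/5547&(42,4)&(32,-85)&47&59&78
\end{array}
\]
Take $r_{i,u}=10^{-6}\,y_{i,u}/\kappa_u$, which is less than $\frac12$. One computes
\[
\begin{array}{c|c|c}
i&\sum_uy_{i,u}U_u&\sum_uy_{i,u}U'_u\\ \hline
0&(-1890,\ 1800)&(2520,\ -2295)\\
1&(-2520,\ 2295)&(3150,\ -2790)\\
2&(-3150,\ 2790)&(3780,\ -3600)
\end{array}
\]
Thus $\sum_uy_{i,u}U_u+\epsilon_{i-1}\sum_uy_{i-1,u}U'_u=0$ for each $i$, and \eqref{second} is rational.
\end{proof}

We fix this graph and write $\cV$ for its set of vertices. We put $m_{vw}=m_{wv}$, with $m_{vw}=0$ if $v$ and $w$ are not joined. The lemma remains true if all weights are multiplied by one positive integer.

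\subsection{The main proposition}
For $x,y\ge0$ let
\[
I(x,y)=2xy+x\,\one_{y>0}+y\,\one_{x>0}.
\]
Given numbers $q_v,\chi_v,\ell_v$, define for $a\in[0,\infty)^\cV$
\begin{equation}\label{defcG}
\cG(a)=\sum_v\Big(q_va_v^2-(\chi_v-2\ell_v)a_v+\ell_v\one_{a_v>0}\Big)-\sum_{\text{edges }vw}m_{vw}\,I(a_v,a_w).
\end{equation}
Expanding \eqref{defG} shows that $\cG(a)=G(\sum a_vD_v)$ when the $D_v$ are components of $D$ with
\[
D_v^2=-q_v,\quad D_v\cdot D_w=m_{vw},\quad (K_X+D_v)\cdot D_v=\chi_v,\quad L\cdot D_v=\ell_v .
\]

\begin{prop}\label{mainprop}
Fix a rational number $c>0$. There are rational numbers $\sigma_v,\bar\sigma_v$, which scale linearly with the weights, and a constant $q_*$, with the following property. Suppose that $q_v\ge q_*$ for all $v$, and that
\begin{equation}\label{parameters}
\begin{aligned}
\ell_v&=\tfrac13c^2q_v-\sigma_v+2\bar\sigma_v,\\
\chi_v&=\tfrac23(c^2+2c)\,q_v-\tfrac2c(\sigma_v-\bar\sigma_v)-2\sigma_v+4\bar\sigma_v .
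\end{aligned}
\end{equation}
Then:
\begin{enumerate}
\item the path $a^*_v(\lambda)=\frac c{t_v}(\lambda-1+t_v)_+$ satisfies $\int_0^1\cG(a^*(\lambda))\,d\lambda=0$;
\item every admissible path $a:[0,T)\to[0,\infty)^\cV$ which is not identically zero satisfies $\int_0^T\cG(a(\lambda))\,d\lambda>0$.
\end{enumerate}
\end{prop}

The path $a^*$ is not admissible, since it is not rational. To prove the proposition we first decouple the vertices by a pointwise inequality, of the kind supplied by Kantorovich potentials in optimal transport. We then treat each vertex by a one-dimensional convexity argument.

\subsection{The technical lemmas}

\begin{lem}\label{young}
Let $0<\theta<1$ and $z=c(1-\theta)$. Put
\[
\phi_\theta(x)=\theta^{-1}(x-z)_+^2+(x-z)_+,\qquad
\psi_\theta(y)=\big(\theta y^2+(2z+1)y+z\big)\one_{y>0}.
\]
Then $I(x,y)\le\phi_\theta(x)+\psi_\theta(y)$ for $x,y\ge0$, with equality if and only if $\theta y=(x-z)_+$.
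\end{lem}

\begin{proof}
If $y=0$, the right side minus the left side is $\phi_\theta(x)$, which vanishes exactly when $x\le z$. Let $y>0$. For $x=0$ the difference is $\psi_\theta(y)>0$. For $0<x<z$ it is $\theta y^2+(2y+1)(z-x)>0$. For $x\ge z$ it is $\theta^{-1}(x-z-\theta y)^2$.
\end{proof}

\begin{lem}\label{oned}
Let $a:[0,T)\to[0,\infty)$ be bounded, convex and nondecreasing, with $a(0)=0$ and $x^*=\sup a>0$. Let $f$ be a bounded Borel function on $[0,x^*]$ with $f(0)=0$, and put $F(x)=\int_0^xf$. Suppose that $F\ge0$ on $[0,x^*]$. Then
\[
\int_0^Tf(a(\lambda))\,d\lambda\ge0 .
\]
The inequality is strict if $F>0$ on $(0,x^*]$. If $F$ has at most one zero $c$ in $(0,x^*]$ and equality holds, then $x^*=c$ and $a$ is affine on the interval where it is positive.
\end{lem}

\begin{proof}
The function $a$ maps the interval $\{a>0\}$ homeomorphically onto $(0,x^*)$, and its inverse is concave. The right derivative of the inverse is positive and nonincreasing. It therefore equals $\mu((x,x^*])$ for a nonzero positive measure $\mu$ on $(0,x^*]$. By Fubini's theorem,
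\[
\int_0^Tf(a(\lambda))\,d\lambda=\int_0^{x^*}f(x)\,\mu((x,x^*])\,dx=\int F\,d\mu .
\]
This is nonnegative, and it vanishes only if $\mu$ is concentrated on the zeros of $F$. If $\mu$ is a point mass at $c$, then $x^*=c$ and the inverse of $a$ is affine.
\end{proof}

\begin{proof}[Proof of Proposition \ref{mainprop}]
For an upper vertex $v$ and a lower vertex $w$ put
\[
\Phi_v=\sum_{w'}m_{vw'}\,\phi_{\theta_{vw'}},\qquad \Phi_w=\sum_{v'}m_{v'w}\,\psi_{\theta_{v'w}} .
\]
For every vertex $v$ define
\[
\sigma_v=\Phi_v(c),\qquad\bar\sigma_v=\frac1c\int_0^c\Phi_v .
\]
We have $\phi_\theta(c)=(c^2+c)\theta$ and $\int_0^c\phi_\theta=(\frac13c^3+\frac12c^2)\theta^2$. The coefficients of $\psi_\theta$ are affine functions of $\theta$ over $\Q$. So Lemma \ref{graph} shows that all $\sigma_v$ and $\bar\sigma_v$ are rational.

Let
\[
f_v(x)=q_vx^2-(\chi_v-2\ell_v)x+\ell_v\one_{x>0}-\Phi_v(x).
\]
By Lemma \ref{young},
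\begin{equation}\label{decouple}
\cG(a)\ge\sum_vf_v(a_v),
\end{equation}
with equality if and only if every edge, from an upper vertex $v$ to a lower vertex $w$, satisfies
\begin{equation}\label{contact}
\theta_{vw}\,a_w=\big(a_v-c(1-\theta_{vw})\big)_+ .
\end{equation}

By \eqref{parameters}, $\chi_v-2\ell_v=\frac43cq_v-\frac2c(\sigma_v-\bar\sigma_v)$. Hence the primitive of $f_v$ is
\[
F_v(x)=\int_0^xf_v=\frac{q_v}3\,x(x-c)^2+\varrho_v(x),
\]
where
\[
\varrho_v(x)=\frac{\sigma_v-\bar\sigma_v}c\,x^2+(2\bar\sigma_v-\sigma_v)x-\int_0^x\Phi_v .
\]
The function $\varrho_v$ does not depend on $q_v$. It is continuous and piecewise polynomial of degree at most three, with finitely many breaks, all in $(0,c)$. It satisfies $\varrho_v(0)=\varrho_v(c)=\varrho_v'(c)=0$. So there is a constant $M$ with $|\varrho_v(x)|\le Mx(x-c)^2$ for all $x\ge0$ and all $v$. Take $q_*>3M$. Then $F_v\ge0$ on $[0,\infty)$, and its only zeros are $0$ and $c$.

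The path $a^*$ satisfies \eqref{contact} for all $\lambda$. Therefore
\[
\int_0^1\cG(a^*)\,d\lambda=\sum_v\frac{t_v}c\,F_v(c)=0,
\]
which is (1).

Let $a$ be admissible. By \eqref{decouple} and Lemma \ref{oned}, $\int_0^T\cG(a)\,d\lambda\ge0$. Suppose that equality holds. Then \eqref{contact} holds for almost every $\lambda$, hence for all $\lambda$. Also, each $a_v$ either vanishes identically, or is affine where it is positive and tends to $c$ as $\lambda\to T$. In the second case its slope is rational, because it is rational at rational points.

If $a\not\equiv0$, choose an edge $vw$ with $a_v\not\equiv0$ or $a_w\not\equiv0$. By \eqref{contact}, both functions are positive near $T$, and the ratio of their slopes is $\theta_{vw}$. This is impossible, since $\theta_{vw}$ is irrational. Thus (2) holds.
\end{proof}

We shall use the two values $c=\frac1{20}$ and $c=1$. After multiplying the weights by a positive integer, we may assume that $\sigma_v,\bar\sigma_v\in41\Z$ for both values. We also enlarge $q_*$ so that $q_v\ge q_*$ and \eqref{parameters} imply
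\begin{equation}\label{large}
q_v\ge1+\sum_wm_{vw},\qquad \ell_v\ge1+c\sum_wm_{vw}.
\end{equation}

\section{The configuration in an ambient surface}\label{ambient}

\subsection{The surface $S$}\label{surfaceS}
Let $Z$ be a smooth projective surface and $H$ a very ample divisor on it. Let $d$ be a positive integer with $d^2H^2\ge\max m_{vw}$. Let $q_v$ be integers with
\[
q_v\ge\max(q_*,\ 10d^2H^2+5),
\]
and define $\ell_v,\chi_v$ by \eqref{parameters}.

Choose twelve general curves in $|dH|$, indexed by $\cV$. They are smooth, of the same genus $g$, and their sum has simple normal crossings. For each pair $v\ne w$, blow up all but $m_{vw}$ of their $d^2H^2$ common points. The strict transforms then have self-intersection at least $-10d^2H^2$. Blow up further general points on each of them until its self-intersection is $-q_v$. We obtain a surface $S$ with smooth curves $C_v$ of genus $g$, crossing normally, such that
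\[
C_v^2=-q_v,\qquad C_v\cdot C_w=m_{vw}\quad(v\ne w).
\]
For each $v$ fix an exceptional curve $E_v$ with $E_v\cdot C_w=\delta_{vw}$.

Write $C_a=\sum a_vC_v$ and $\langle C_a\rangle=\sum_{a_v>0}C_v$. By \eqref{large},
\begin{equation}\label{definite}
-C_a^2\ge|a|^2\qquad\text{for all }a\in\R^\cV .
\end{equation}
Let $\Theta$ be an ample divisor on $S$. There is a unique divisor $P=\Theta+C_b$ orthogonal to all $C_v$. The matrix $(-C_v\cdot C_w)$ is positive definite with nonpositive entries off the diagonal, so its inverse has nonnegative entries and $b\ge0$. After multiplying $\Theta$ by an integer, $P$ is integral. It is nef, and $P^2>0$.

The orthogonal complement of the $C_v$ in $\mathrm{NS}(S)_\Q$ is indefinite of rank at least five. By Meyer's theorem \cite{Se} it contains a class $\zeta\ne0$ with $\zeta^2=0$. By the Hodge index theorem, $P\cdot\zeta\ne0$.

All these data are now fixed. We introduce a large integer $k$, and $O(1)$ denotes a number or a numerical class which is bounded independently of $k$.

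We write every effective $\R$-divisor on $S$ as
\[
N=C_a+R,
\]
where no $C_v$ is a component of $R$. Then $P\cdot N=P\cdot R\ge\Theta\cdot R$. Hence, for $\xi$ in a bounded set of classes,
\begin{equation}\label{small}
|\xi\cdot R|\le O(1)\,P\cdot R .
\end{equation}
Together with the Nakai--Moishezon criterion this gives:
\begin{equation}\label{ample}
\begin{gathered}
\text{if $\xi$ is bounded and $\xi\cdot C_v>0$ for all $v$,}\\
\text{then $jP+\xi$ is ample for all large real $j$.}
\end{gathered}
\end{equation}

Finally, let $K'$ and $\Lambda$ be classes on $S$ with $(K'+C_v)\cdot C_v=\chi_v$ and $\Lambda\cdot C_v=\ell_v$. Expanding the left side below, we find
\begin{multline}\label{expand}
(K'+\langle C_a\rangle)\cdot(\Lambda-N)-(\Lambda-N)^2+\Lambda\cdot(\Lambda-K')\\
=\cG(a)+(2\Lambda-K'-\langle C_a\rangle)\cdot R-2C_a\cdot R-R^2 .
\end{multline}
By \eqref{large} we also have
\begin{equation}\label{positive}
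(\Lambda-C_a)\cdot C_v\ge1\qquad\text{for }a\in[0,c]^\cV .
\end{equation}

\subsection{The contribution of the other curves}
For $N=C_a+R$ put
\[
G_k(N)=\cG(a)+8k\,P\cdot R-2C_a\cdot R-R^2 .
\]

\begin{prop}\label{room}
The following holds for all large $k$. Let $(N_\lambda)_{0\le\lambda<T}$ be an admissible path of effective divisors on $S$, not identically zero, with $\sup_\lambda P\cdot N_\lambda<\frac{21}2kP^2$. Then
\[
\int_0^TG_k(N_\lambda)\,d\lambda>0 .
\]
\end{prop}

\begin{proof}
The constants $M_i$ below do not depend on $k$ or $N$. Put
\[
y=P\cdot N,\qquad h(y)=7ky-y^2/P^2 .
\]
Choose $a'\in\R^\cV$ such that $R_0=R+C_{a'}$ is orthogonal to all $C_v$. By \eqref{small} and \eqref{defcG} there is $M_1$ with
\[
|a'|\le M_1y,\qquad \cG(a)\ge-C_a^2-M_1(1+|a|).
\]
The Hodge index theorem and \eqref{definite} give
\[
N^2=R_0^2+C_{a-a'}^2\le y^2/P^2-|a-a'|^2 .
\]
Therefore
\[
G_k(N)\ge h(y)+ky+|a-a'|^2-M_1(1+|a|).
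\]
Now
\[
|a-a'|^2\ge(M_1+1)|a-a'|-(M_1+1)^2\ge(M_1+1)(|a|-M_1y)-(M_1+1)^2 .
\]
Put $M_2=M_1+(M_1+1)^2$. For $k\ge M_1(M_1+1)$ we obtain
\begin{equation}\label{far}
G_k(N)\ge h(y)+|a|-M_2 .
\end{equation}
If $|a|\le M_2$, then $2C_a\cdot R\le M_3y$ by \eqref{small}. Also $R^2\le y^2/P^2$ by the Hodge index theorem. So for $k\ge M_3$,
\begin{equation}\label{near}
G_k(N)\ge h(y)+\cG(a)\qquad\text{if }|a|\le M_2 .
\end{equation}

Along the path, $|a(\lambda)|$ is continuous and nondecreasing. Let $T'>0$ be the supremum of the $\lambda<T$ with $|a(\lambda)|\le M_2$. By \eqref{far} and \eqref{near},
\[
\int_0^TG_k(N_\lambda)\,d\lambda\ge\int_0^Th(y)\,d\lambda+\int_0^{T'}\cG(a)\,d\lambda+\int_{T'}^T(|a|-M_2)\,d\lambda .
\]
The function $y(\lambda)$ is convex and nondecreasing, and
\[
\int_0^yh=y^2\Big(\frac{7k}2-\frac y{3P^2}\Big)>0\qquad\text{for }0<y<\tfrac{21}2kP^2 .
\]
By Lemma \ref{oned}, the first integral on the right is positive unless $y\equiv0$. By Proposition \ref{mainprop}, the second is positive unless $a\equiv0$ on $[0,T')$. The third is positive unless $T'=T$. If all three vanish, then $R\equiv0$ and $a\equiv0$, which is excluded.
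\end{proof}

\subsection{A criterion}
Both constructions use the following statement, in which $k$ is as in Proposition \ref{room}.

\begin{prop}\label{criterion}
Let $(X,L)$ be normalized, and let $p:X\to S$ be a generically finite morphism of degree $n$. Suppose that the divisors $p^*C_v$ are components of a simple normal crossing divisor $D$, which we use to define $G$. Suppose also that:
\begin{enumerate}
\item[(i)] $P\cdot p_*L<\frac{21}2nkP^2$;
\item[(ii)] for $a\in[0,c]^\cV$, the class $L-p^*C_a$ is ample and $G(p^*C_a)=n\,\cG(a)$;
\item[(iii)] if $N$ is effective, $L-N$ is nef and $\bar N=p_*N/n$, then $G(N)\ge n\,G_k(\bar N)$, with strict inequality if $\bar N=0$ and $N\ne0$.
\end{enumerate}
Then $(X,L)$ is K-stable and is not uniformly K-stable.
\end{prop}

\begin{proof}
Take a nontrivial normal ample test configuration, and let $N_\lambda$ be the path given by Theorem \ref{paths}(a). The path $\bar N_\lambda$ is admissible. Since $L-N_\lambda$ and $P$ are nef, (i) gives $\sup P\cdot\bar N_\lambda<\frac{21}2kP^2$. There are three cases.
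\begin{itemize}
\item If $\bar N_\lambda\not\equiv0$, then $\int G(N_\lambda)\,d\lambda>0$ by (iii) and Proposition \ref{room}.
\item If $\bar N_\lambda\equiv0$ and $N_\lambda\not\equiv0$, the same holds by the strict inequality in (iii).
\item If $N_\lambda\equiv0$, the integral is zero and the inequality in Theorem \ref{paths}(a) is strict.
\end{itemize}
In every case $\DF\ge\MNA>0$. So $(X,L)$ is K-stable.

Next choose rational numbers $t'_v\in(0,1]$ tending to $t_v$. Apply Theorem \ref{paths}(b) to the curves $p^*C_v$ and the numbers $c,t'_v$, as (ii) allows. By dominated convergence and Proposition \ref{mainprop}(1), the resulting test configurations satisfy
\[
\frac V2\,\MNA\longrightarrow n\int_0^1\cG(a^*(\lambda))\,d\lambda=0 .
\]
On the other hand, $V-(L-N)^2=N\cdot(2L-N)\ge N\cdot L$ when $N$ is effective and $L-N$ is nef. Hence
\[
\liminf V\JNA\ge\int_0^1L\cdot p^*C_{a^*(\lambda)}\,d\lambda>0 .
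\]
So $(X,L)$ is not uniformly K-stable.
\end{proof}

\section{Examples in every birational class}\label{blowup}

In this section we prove Theorem \ref{main1}. Starting from $S$, we blow up many points, with small weights, on one further curve. This makes the average scalar curvature negative. It also allows us to control all the new exceptional curves by a single intersection number.

\subsection{The construction}
Take $c=\frac1{20}$. Let $d$ be a large multiple of $41$, and let $2g-2=dH\cdot(dH+K_Z)$. By \eqref{parameters}, the condition $\chi_v=2g-2$ reads
\[
q_v=\tfrac{600}{41}\,\big(2g-2+42\sigma_v-44\bar\sigma_v\big).
\]
These numbers are integers, and they exceed $14d^2H^2$ for large $d$. Fix $d$ so large that they satisfy the requirements of Section \ref{surfaceS}, that $g\ge2$, and that $H^0(Z,T_Z(-dH))=0$. Let $S$ be the resulting surface. Then \eqref{expand} applies with $K'=K_S$.

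Fix a rational number $0<e\le\frac1{44}$ such that $e\,(K_S+4\Theta)\cdot C_v<1$ for all $v$. By Theorem \ref{reider}, the divisor $11kP+K_S+4\Theta$ is very ample. Let $B$ be a general member of its linear system. Then $B$ is smooth and irreducible, and $B+\sum C_v$ has simple normal crossings.

Put $\Lambda_0=10kP+\sum\ell_vE_v$. Choose a positive integer $J$ such that
\[
W:=J(e+e^2)
\]
differs from $\Lambda_0\cdot(\Lambda_0-K_S)$ by at most $1$. For $\Lambda=\Lambda_0+s\zeta$, the equation
\begin{equation}\label{W}
\Lambda\cdot(\Lambda-K_S)=W
\end{equation}
is linear in $s$, and the coefficient of $s$ is $20kP\cdot\zeta+O(1)$. So for large $k$ it has a bounded rational solution. We fix this solution. Then
\begin{equation}\label{sizes}
\Lambda=10kP+O(1),\qquad\Lambda\cdot C_v=\ell_v,\qquad B\cdot\Lambda-W=10k^2P^2+O(k).
\end{equation}

Let $p:X\to S$ be the blow-up of $J$ distinct points of $B$, lying neither on the $C_v$ nor on the exceptional curves of $S\to Z$. Thus $X$ is a blow-up of $Z$ at distinct points. Let $E'_1,\dots,E'_J$ be the new exceptional curves and $\tilde B$ the strict transform of $B$. Put
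\[
L=p^*\Lambda-e\sum_jE'_j,\qquad D=\tilde B+\sum_vp^*C_v .
\]
We have $L^2=\Lambda^2-Je^2$ and $K_X\cdot L=K_S\cdot\Lambda+Je$. So $K_X\cdot L=L^2$ by \eqref{W}.

\subsection{Verification of the criterion}
We check the hypotheses of Proposition \ref{criterion}, with $n=1$ and $k$ large. Condition (i) follows from \eqref{sizes}.

\begin{lem}
Condition \textup{(ii)} holds. In particular $L$ is ample.
\end{lem}

\begin{proof}
Let $a\in[0,c]^\cV$. We have
\[
L-p^*C_a=p^*(\Lambda-C_a-eB)+e\tilde B .
\]
The class $\Lambda-C_a-eB=(10-11e)kP+O(1)$ is positive on each $C_v$, by \eqref{positive} and the choice of $e$. So it is ample by \eqref{ample}. Hence $L-p^*C_a$ is positive on all curves other than $\tilde B$ and the $E'_j$. Its degree on $E'_j$ is $e$. Its degree on $\tilde B$ is
\[
B\cdot\Lambda-B\cdot C_a-Je\ge B\cdot\Lambda-W-O(1)>0 .
\]
It is represented by a nonzero effective divisor, so its square is positive as well. Thus it is ample. The identity $G(p^*C_a)=\cG(a)$ is the observation following \eqref{defcG}.
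\end{proof}

\begin{lem}
Condition \textup{(iii)} holds.
\end{lem}

\begin{proof}
Write $p_*N=C_a+R$, and put $\Lambda'=\Lambda-p_*N$. Then $\Lambda'$ is nef, and
\[
L-N=p^*\Lambda'-\sum_je_jE'_j\qquad\text{with }e_j\ge0 .
\]
Let $\epsilon=1$ if $\tilde B$ occurs in $N$, and $\epsilon=0$ otherwise. By \eqref{defG},
\begin{equation}\label{split}
G(N)=(K_S+\langle C_a\rangle)\cdot\Lambda'-\Lambda'^2+\Sigma,
\end{equation}
where
\[
\Sigma=\sum_j(e_j+e_j^2)+\epsilon\Big(B\cdot\Lambda'-\sum_je_j\Big).
\]
We claim that
\begin{equation}\label{claim}
\Sigma\ge W-(1+2e)\,B\cdot R .
\end{equation}

Suppose first that $\epsilon=0$. The effective divisor $N-p^*C_a$ does not contain $\tilde B$, and its degree on $E'_j$ is $e-e_j$. Hence
\[
0\le(N-p^*C_a)\cdot\tilde B=B\cdot R-\sum_j(e-e_j).
\]
Since $e_j+e_j^2\ge e+e^2-(1+2e)(e-e_j)$, summing over $j$ gives \eqref{claim}.

Suppose next that $\epsilon=1$. Then
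\[
\Sigma\ge B\cdot\Lambda'=B\cdot\Lambda-B\cdot C_a-B\cdot R .
\]
As $\Lambda'$ is nef, $\Theta\cdot C_a\le\Theta\cdot\Lambda=O(k)$. Therefore $B\cdot C_a=(K_S+4\Theta)\cdot C_a=O(k)$. By \eqref{sizes}, $B\cdot\Lambda-B\cdot C_a\ge W$ for large $k$. Since $B\cdot R\ge0$, the claim follows in this case too.

Combining \eqref{split}, \eqref{claim}, \eqref{W} and \eqref{expand}, we get
\[
G(N)\ge\cG(a)+\big(2\Lambda-K_S-\langle C_a\rangle-(1+2e)B\big)\cdot R-2C_a\cdot R-R^2 .
\]
The class in parentheses is $(9-22e)kP+O(1)$, and $9-22e\ge\frac{17}2$. By \eqref{small}, its product with $R$ is at least $8kP\cdot R$ for large $k$. Thus $G(N)\ge G_k(p_*N)$.

Finally let $p_*N=0$ and $N\ne0$. Then $N=\sum n_jE'_j$ with $n_j\ge0$ not all zero, and $e_j=e+n_j$. So $G(N)=\sum(e_j+e_j^2)-W>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
By Proposition \ref{criterion}, $(X,L)$ is K-stable and not uniformly K-stable.

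A holomorphic vector field on $X$ is tangent to the smooth curve $p^*C_v$, whose normal bundle is negative. It vanishes along this curve because $g\ge2$. By Hartogs' theorem it descends to $Z$, where it gives a section of $T_Z(-dH)$. So it is zero.

By Theorem \ref{bdl}, $c_1(L)$ contains no cscK metric. In the absence of holomorphic vector fields, every extremal metric is cscK. It remains to replace $L$ by a multiple which is a line bundle.
\end{proof}

\section{An example with ample canonical bundle}\label{cover}

Here the second blow-up is replaced by a double cover.

\begin{proof}[Proof of Theorem \ref{main2}]
Take $c=1$ and $Z=\PP^2$, and fix $d$ with $d^2\ge\max m_{vw}$. Let all $q_v$ be equal to a large integer $q$, and let $S$ be the surface of Section \ref{surfaceS}. By \eqref{parameters}, $\chi_v=2q-4\sigma_v+6\bar\sigma_v$ is an integer. Put
\[
\Psi=10kP+\sum_v(\chi_v-2g+2)E_v,\qquad K'=K_S+\Psi .
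\]
Then $(K'+C_v)\cdot C_v=\chi_v$. We have
\[
K'\cdot C_v=\chi_v+q,\qquad (2\Psi-K_S)\cdot C_v=2\chi_v-3(2g-2)-q .
\]
Both numbers differ from $3q$ by constants independent of $q$. Fix $q$ so large that they are at least $3$. For large $k$, the class $K'$ is ample by \eqref{ample}, and $2\Psi$ is very ample by \eqref{small} and Theorem \ref{reider}.

Let $B\in|2\Psi|$ be general and let $p:X\to S$ be the double cover branched along $B$. Then $X$ is smooth and $K_X=p^*K'$ is ample. In particular $X$ has no nonzero holomorphic vector field. A double cover branched along a smooth ample curve has the same fundamental group as its base \cite{Co}, so $X$ is simply connected. The curves $p^*C_v$ are smooth and irreducible, and their sum $D$ has simple normal crossings.

Let $\xi=\sum_v(\ell_v-\chi_v-q)E_v$, and put
\[
\Lambda=K'+\xi+s\zeta,\qquad s=-\frac{\xi\cdot(K'+\xi)}{\zeta\cdot(K'+2\xi)} .
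\]
The number $s$ is rational. It is bounded as $k\to\infty$ because $P\cdot\zeta\ne0$. We have
\[
\Lambda=10kP+O(1),\qquad\Lambda\cdot C_v=\ell_v,\qquad\Lambda\cdot(\Lambda-K')=0 .
\]
So $L=p^*\Lambda$ satisfies $K_X\cdot L=L^2$.

We check Proposition \ref{criterion} with $n=2$. Condition (i) is clear. Condition (ii) follows from \eqref{positive}, \eqref{ample} and \eqref{expand}, since $p$ is finite.

For (iii), write $\bar N=C_a+R$ and $\Lambda'=\Lambda-\bar N=\frac12p_*(L-N)$. The coefficient of $p^*C_v$ in $N$ is $a_v$, so $\langle N\rangle=p^*\langle C_a\rangle$. The class $L-N-p^*\Lambda'$ is orthogonal to all classes pulled back from $S$. The Hodge index theorem therefore gives $(L-N)^2\le2\Lambda'^2$. Using \eqref{expand}, we obtain
\begin{align*}
\tfrac12G(N)&\ge(K'+\langle C_a\rangle)\cdot\Lambda'-\Lambda'^2\\
&=\cG(a)+(2\Lambda-K'-\langle C_a\rangle)\cdot R-2C_a\cdot R-R^2 .
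\end{align*}
Since $2\Lambda-K'-\langle C_a\rangle=10kP+O(1)$, the last line is at least $G_k(\bar N)$ for large $k$, by \eqref{small}. Finally, $\bar N=0$ implies $N=0$.

Thus $(X,L)$ is K-stable and not uniformly K-stable. We conclude by Theorem \ref{bdl} as before.
\end{proof}

\begin{proof}[Proof of Corollary \ref{flow}]
Both flows preserve the K\"ahler class. Suppose that $\omega_j\in c_1(L)$, that $\tau_j$ are automorphisms of $X$, and that $\tau_j^*\omega_j$ converges to a cscK metric $\omega_\infty$. The classes $\tau_j^*c_1(L)$ are integral, so they equal $[\omega_\infty]$ for large $j$. Then $(\tau_j^{-1})^*\omega_\infty$ is a cscK metric in $c_1(L)$, a contradiction.
\end{proof}

\section{Further remarks and problems}

Our examples also show that on a fixed surface K-stability is not an open condition on the polarization.

\begin{prop}
In Theorem \ref{main1}, the polarization $L$ constructed above is a limit of K-unstable ample $\Q$-line bundles on $X$.
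\end{prop}

\begin{proof}
For small rational $\eta>0$, replace $\Lambda$ in Section \ref{blowup} by $\Lambda-\eta\sum E_v+s_\eta\zeta$. Here $s_\eta$ is chosen so that \eqref{W} still holds; it is rational and tends to $0$ with $\eta$. The new polarization is normalized, and it stays ample after subtracting $p^*C_a$ for $a\in[0,c]^\cV$. Each $\ell_v$ drops by $\eta$, so $\cG(a)$ drops by $\eta\sum_v(2a_v+\one_{a_v>0})$. The integral along $a^*$ therefore becomes negative. By Theorem \ref{paths}(b), a nearby rational path gives a test configuration with $\MNA<0$. Theorem \ref{bhj} completes the proof.
\end{proof}

The sign of the average scalar curvature was used in Theorem \ref{paths}(a), where it ensures that divisors lying over points of $X$ can only increase the energy. All our examples have $\underline S<0$, whereas polarized toric surfaces have $\underline S>0$.

\begin{ques}
Does Conjecture \ref{ytd} hold for polarized surfaces with $K_X\cdot L\le0$? In particular, does it hold for arbitrary polarizations of del Pezzo surfaces?
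\end{ques}

The path $a^*$ describes a degeneration along the twelve curves which is not algebraic. It would be interesting to see it analytically.

\begin{ques}
On the surfaces of Theorems \ref{main1} and \ref{main2}, does the pseudo-Calabi flow form cusps along the twelve curves, at relative rates given by the irrational numbers $\theta_{vw}$?
\end{ques}

\end{document}
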